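\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\bp}{\overline\psi}
\newcommand{\fin}{f^{\rm in}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Sharp stability thresholds for an active suspension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
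We study the isotropic equilibrium of a kinetic model of rod-like swimmers on the torus, throughout the linearly stable range, with rotational diffusivity $\nu$ and with no need for translational diffusion. In dimensions two and three, perturbations of size $\delta\nu^{1/2}$ in $H^s_xL^2_p$, $s>d/2$, converge to their spatial averages at the rate $\nu^{1/2}$, while larger ones can undergo norm inflation. The best previous threshold in this range was $\nu^{3/2}$. For three-dimensional perturbations that are also smooth in the orientation, we prove enhanced dissipation and Landau damping up to size $\nu^\beta$, for every $\beta>1/3$. A chain of echoes shows that the damping estimate is false for every $\beta<1/3$. It also shows that, when $\nu=0$, the linear Landau damping estimate of Albritton and Ohm has no nonlinear analogue in any Sobolev space.
\end{abstract}

\section{Introduction}

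Let $\psi(x,p,t)$ be the density of rod-like swimmers with position $x\in\T^d=\R^d/(2\pi\mathbb Z)^d$ and orientation $p\in S^{d-1}$, where $d=2,3$. In the dilute model of Saintillan--Shelley \cite{SS} and Subramanian--Koch \cite{SK}, written in the units of Albritton and Ohm \cite{AO},
\begin{gather}
\p_t\psi+(p+u)\cdot\nabla_x\psi+\dv_p[(I-p\otimes p)(\nabla u\,p)\psi]=\nu\Delta_p\psi+\kappa\Delta_x\psi,\label{eq:model}\\
-\Delta u+\nabla q=\iota\dv\int_{S^{d-1}}\psi\,p\otimes p\,dp,\qquad \dv u=0,\qquad\int u\,dx=0.\label{eq:stokes}
\end{gather}
Here $\iota=+$ for pullers and $\iota=-$ for pushers. We write $\psi=\bp+f$, with $\bp\ge0$ constant and $\iint f=0$. The $x$-average of $f$ is denoted by $f_0$, and $f_{\neq}=f-f_0$.

Linear stability is governed by $\gamma_0(z)=\int_{S^{d-1}}p_1^2p_2^2(z+ip_1)^{-1}dp$, which extends continuously to $\Re z\ge0$. The \emph{Penrose condition}
\begin{equation}\label{eq:P}
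1+\iota d\,y\,\gamma_0(z)\neq0\qquad\text{for all }0\le y\le\bp,\quad\Re z\ge0,
\end{equation}
holds for all pullers, and for pushers exactly when $\bp$ is below the critical concentration $\bp^*$ of \cite{AO}. Under \eqref{eq:P}, solutions of the linearized equations with $\nu=\kappa=0$ satisfy
\begin{equation}\label{eq:AO}
\int_0^\infty\jb t^\alpha\|\nabla u\|_{L^2}^2\,dt\les\|\fin\|_{L^2_xH^{d+1}_p}^2\qquad\text{for every }\alpha<d.
\end{equation}
This is \cite[Theorem 1.1]{AO}. When $\nu>0$, the same mixing accelerates diffusion to the time scale $\nu^{-1/2}$. \emph{How large can a perturbation be, in terms of $\nu$, before the nonlinearity defeats these two effects?}

Coti Zelati, Dietert and G\'erard-Varet \cite{CDG2} proved stability for data of size $\nu^{3/2}$ in $H^s_xL^2_p$ and posed the optimal threshold as an open problem. We find that the answer depends on the regularity in $p$.
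\begin{itemize}
\item \emph{Rough orientations.} In $H^s_xL^2_p$, the threshold for uniform stability and enhanced dissipation is $\nu^{1/2}$, up to constants.
\item \emph{Smooth orientations.} In $H^N_{x,p}$, with $N$ large and $d=3$, the threshold exponent for Landau damping is $1/3$.
\end{itemize}

\subsection{Main results}
We abbreviate $\cH^s=H^s_xL^2_p$. Constants may depend on $d$, $\iota$, $\bp$ and the fixed exponents, but never on $\nu$ or $\kappa$. Strong solutions are discussed in Appendix~\ref{app}.

\subsubsection{Enhanced dissipation}

\begin{theorem}[Stability below $\nu^{1/2}$]\label{thm:A}
Let $d\in\{2,3\}$, $s>d/2$, and assume \eqref{eq:P}. There exist $\delta,c,\nu_0>0$, with $\nu_0=1$ if $\iota=+$, such that the following holds. If $0<\nu\le\nu_0$, $\kappa\ge0$ and
\[
\e:=\|\fin\|_{\cH^s}\le\delta\nu^{1/2},
\]
then the strong solution is global, $\nu^{1/2}\|\nabla_pf\|_{L^2(\R_+;\cH^s)}\les\e$, and
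\begin{equation}\label{eq:decay}
\|f_{\neq}(t)\|_{\cH^s}+\|\nabla u\|_{L^2(t,\infty;H^s)}\les e^{-c\nu^{1/2}t}\e,\qquad\|f_0(t)\|_{L^2_p}\les e^{-c\nu t}\e.
\end{equation}
\end{theorem}

The proof uses no pointwise mixing estimate. It rests on an $L^2_t$ bound for $\nabla u$ that holds for rough data and gains half a derivative in $x$. Used bilinearly, this gain pays for the derivative lost in $u\cdot\nabla_xf$.

\subsubsection{Norm inflation}

\begin{theorem}[Inflation above $\nu^{1/2}$]\label{thm:B}
Let $d\in\{2,3\}$ and $s>d/2$. There exist $c,M_0>0$ with the following property. Let $0<\nu\le1$, $0\le\kappa\le\nu$, $M_0\le M\le\nu^{-1/24}$ and $\e=M\nu^{1/2}$. Then the solution with
\[
\fin=\e\big(p_1p_2\cos x_1+\sin(\nu^{-1/2}p_1)\big),\qquad\|\fin\|_{\cH^s}\approx\e,
\]
satisfies $\|f(t)\|_{\cH^s}>\min(cM^s\e,1)$ at some time $t\le1$.
\end{theorem}

Thus \eqref{eq:decay} fails if $\delta$ is replaced by any function of $\nu$ that tends to infinity as $\nu\to0$. Moreover, given $\beta<1/2$, one can take $M$ to be a small power of $1/\nu$ and $s$ large. Data of size at most $\nu^\beta$ then reach size one.

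\subsubsection{Landau damping}
The preceding example oscillates rapidly in $p$. For smooth data one can go further. Let $f^L$, with velocity $u^L$, solve the linearized equations with $\nu=0$ and with the same $\kappa$ and $\fin$.

\begin{theorem}[Landau damping below $\nu^{1/3}$]\label{thm:C}
Let $d=3$, let $s\ge2$ be an integer, and assume \eqref{eq:P}. There is $N=N(s)$ such that, for all $\beta>1/3$ and $\alpha\in(1,3/2)$, the following holds for sufficiently small $\nu>0$ and all $\kappa\ge0$. If
\[
\e:=\|\fin\|_{H^N(\T^3\times S^2)}\le\nu^\beta,
\]
then the solution is global and satisfies \eqref{eq:decay}. In addition, $\|\nabla u-\nabla u^L\|_{L^2(\R_+;H^s)}\les\nu^{\alpha/6}\e$ and
\begin{equation}\label{eq:LD}
\int_0^\infty\min(\jb t,\nu^{-1/3})^\alpha\,\|\nabla u\|_{H^s}^2\,dt\les\e^2.
\end{equation}
\end{theorem}

The weights with $\alpha>1$ are those for which \eqref{eq:AO} makes $\nabla u$ integrable in time. Heuristically, an echo at time $t$ has strength $\e t$. Diffusion erases the filaments that carry it at time $\nu^{-1/3}$, except near the poles of each mode. This explains the exponent $1/3$, even though the global dissipation time is $\nu^{-1/2}$.

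\subsubsection{Echoes}

\begin{theorem}[Echoes above $\nu^{1/3}$]\label{thm:D}
Let $d\in\{2,3\}$, $\kappa=0$, and assume \eqref{eq:P}. Fix $N\in\mathbb N$ and $\delta\in(0,1/20)$. For all large $T$ and all $0\le\nu\le T^{-3-4\delta}$, there is a smooth solution on $[0,T]$ with
\[
\|\fin\|_{H^N}\les T^{-1+\delta},\qquad\|\nabla u\|_{L^2(T/4,T;L^2)}\gtrsim T^{-3/2-5\delta}.
\]
\end{theorem}

For these solutions,
\[
\int_0^T\jb t^\alpha\|\nabla u\|_{L^2}^2\,dt\gtrsim T^{\alpha-1-12\delta}\|\fin\|_{H^N}^2.
\]
Taking $\nu=T^{-3-4\delta}$ with $\delta$ small shows that \eqref{eq:LD} fails for every $\beta<1/3$, every $\alpha>1$ and every $N$. Taking $\nu=0$ shows that no estimate of the form \eqref{eq:AO} with $\alpha>1$ holds for the nonlinear equations in any $H^N$ neighborhood of $\bp$, even with the $H^N$ norm on the right.

\subsection{Comparison with existing literature}

\subsubsection{Active suspensions}
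On the torus, \cite{AO} proves nonlinear stability for pullers when $\e\ll\min(\nu,\kappa)$. It also proves enhanced dissipation at the rate $\lambda_\nu=\nu^{1/2}/(1+|\log\nu|)$ when $\bp\ll\lambda_\nu$ and $\e^2\ll\min(\nu,\kappa)\lambda_\nu$. Linear mixing and enhanced dissipation in the whole stable range were obtained for $d=3$ in \cite{CDG1}.

The closest result is \cite[Theorem 1]{CDG2}. For $d=3$, integer $s>7/2$, small $\nu$ and $\|\fin\|_{\cH^s}\ll\nu^{3/2}$, it gives $\|f(t)\|_{\cH^s}\les\nu^{-1/2}\|\fin\|_{\cH^s}$, uniformly in $\kappa$. That theorem allows ellipsoids with a Jeffery parameter $\gamma\in[-1,1]$. So does the proof of Theorem~\ref{thm:A}, after replacing $\iota\bp$ by $\gamma\iota\bp$ in the linear term.

\subsubsection{Kinetic theory and shear flows}
The exponents $1/2$ and $1/3$ are known in problems where mixing has no critical points. For two-dimensional Couette flow, see \cite{MZ1,LMZ} at low regularity and \cite{MZ2,WZ} at high regularity. For weakly collisional plasmas, stability below $\nu^{1/3}$ is due to \cite{B2,CLN}. Zhao and Zi recently proved the sharpness of that exponent \cite{ZZ2} and a sharp $\nu^{1/2}$ threshold at low regularity \cite{ZZ1}. On the sphere, mixing is only algebraic. The force in \eqref{eq:model} is also no smoother than $f$.

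Several of our tools are borrowed. Section~\ref{sec:A} combines Kato smoothing \cite{K}, the interpolation behind velocity averaging \cite{GLPS}, complex deformation in viscosity limits \cite{GZ}, and Wei's resolvent multiplier \cite{W}. Deriving thresholds from space-time estimates follows \cite{CLWZ}. Section~\ref{sec:C} uses a quasilinear approximation as in \cite{CWZ,NZ} and splits time at $\nu^{-1/6}$ as in \cite{WZ}. Nonlinear echo chains in Sobolev spaces originate in \cite{B1}, and the idea of linearizing about a freely transported wave appears in \cite{Z,ZZ2}. In Section~\ref{sec:D} we control the chain with a weight that grows geometrically in $k$ at the rate of a single echo.

\subsection{Future directions}
Theorem~\ref{thm:C} does not cover $d=2$, the endpoint $\beta=1/3$, or the weights $3/2\le\alpha<3$. Theorems~\ref{thm:B} and~\ref{thm:D} describe transient growth, and they do not decide whether the solutions eventually return to equilibrium. Nonlinear Landau damping for analytic data at $\nu=0$ also remains open.

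\section{Enhanced dissipation}\label{sec:A}

Write $f=\sum_kf_k(p,t)e^{ik\cdot x}$, and let $\|\cdot\|$ be the norm of $L^2(S^{d-1})$. For $k\ne0$, set
\[
\hat k=k/|k|,\qquad b_k(p)=(\hat k\cdot p)(I-\hat k\otimes\hat k)p,\qquad w_k[f]=\int b_kf_k\,dp,
\]
and put $b_0=w_0=0$. By \eqref{eq:stokes}, $(\nabla u)_k=-\iota w_k\otimes\hat k$, so $w=w[f]$ and $\nabla u$ have the same Sobolev norms. Define
\begin{gather*}
L=-p\cdot\nabla_x+\nu\Delta_p+\kappa\Delta_x,\qquad(\cM a)_k=-\iota d\bp\,b_k\cdot a_k,\qquad\cL f=Lf+\cM w[f],\\
B(v,g)=-v\cdot\nabla_xg-\dv_p[(I-p\otimes p)(\nabla v\,p)g].
\end{gather*}
The equation for the perturbation is $\p_tf=\cL f+B(u,f)$. We assume \eqref{eq:P} throughout this section.

\subsection{Linear estimates}
For $0<\nu\le1$ and $\Re z\ge0$, let
\[
\gamma_\nu(z)=\int p_1p_2\,(z+ip_1-\nu\Delta_p)^{-1}(p_1p_2)\,dp.
\]
The inverse exists by the Fredholm alternative: the energy identity forces an element of the kernel to be constant, and hence zero.

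\begin{lemma}[Viscous Penrose condition]\label{lem:gamma}
We have $|\gamma_\nu|\les1$ and $\Re\gamma_\nu\ge0$, and $\gamma_\nu\to\gamma_0$ uniformly on $\Re z\ge0$ as $\nu\to0$. Hence there is $\nu_0\in(0,1]$, equal to $1$ if $\iota=+$, such that $|1+\iota dy\gamma_\nu(z)|\gtrsim1$ for $0\le\nu\le\nu_0$, $0\le y\le\bp$ and $\Re z\ge0$.
\end{lemma}

\begin{proof}
Let $h=(z+ip_1-\nu\Delta_p)^{-1}(p_1p_2)$. Then $\Re\gamma_\nu=\Re z\,\|h\|^2+\nu\|\nabla_ph\|^2\ge0$. By symmetry and analytic elliptic regularity, $h=p_2H(p_1)$ with $H$ holomorphic near $[-1,1]$. With $\varrho(\mu)=(1-\mu^2)^{(d-1)/2}$, we have
\[
(z+i\mu+(d-1)\nu)H-\frac\nu\varrho\big((1-\mu^2)\varrho H'\big)'=\mu,\qquad\gamma_\nu=c_d\int_{-1}^1\mu H\varrho\,d\mu.
\]
The only finite singular points of this ODE are $\pm1$, so $H$ extends to the lower half-plane.

Deform $[-1,1]$ to the arc $\mu(\xi)=\xi-i\delta(1-\xi^2)$, $|\xi|\le1$, and let $V(\xi)=H(\mu(\xi))$. The functions $\mu'$ and $(1-\mu^2)/(1-\xi^2)$ are smooth and equal $1+O(\delta)$ in $C^1$. So there are functions $A_1,A_2$ with the same properties such that, with $\varrho=\varrho(\xi)$ from now on,
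\begin{equation}\label{eq:V}
(z+i\mu+(d-1)\nu)V-\frac{\nu A_1}\varrho\big(A_2(1-\xi^2)\varrho V'\big)'=\mu,\qquad\gamma_\nu=c_d\int_{-1}^1\frac{\mu V\varrho}{A_1}\,d\xi.
\end{equation}
Let $[V]^2=\int(1-\xi^2)\varrho|V|^2d\xi$. Multiply \eqref{eq:V} by $\varrho\overline V$, integrate, and take real parts. The term $i\mu$ contributes $\delta[V]^2$. By Young's inequality, the second-order term contributes at least $-C\nu\delta^2[V]^2$. For a fixed small $\delta$ we obtain
\[
[V]^2\les\int\varrho|V|\,d\xi\les[V],
\]
because $\varrho/(1-\xi^2)$ is integrable. Thus $[V]\les1$ and $|\gamma_\nu|\les1$.

The same deformation gives $\gamma_0(z)=c_d\int\mu^2\varrho A_1^{-1}(z+i\mu)^{-1}d\xi$. Since $|z+i\mu|\ge\delta(1-\xi^2)$, this is continuous on $\Re z\ge0$ and vanishes at infinity. Let $\nu_n\to0$ and $z_n\to z$, where $z=\infty$ is allowed. By \eqref{eq:V}, every weak limit of $V_n$ for the norm $[\,\cdot\,]$ equals $\mu/(z+i\mu)$, read as $0$ if $z=\infty$. Therefore $\gamma_{\nu_n}(z_n)\to\gamma_0(z)$, which proves uniform convergence. The last assertion follows from \eqref{eq:P} by compactness, or from $\Re\gamma_\nu\ge0$ if $\iota=+$.
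\end{proof}

From now on $0<\nu\le\nu_0$. Space-time norms are taken over a bounded interval $(t_0,t_1)$, and constants do not depend on it. Consider
\begin{equation}\label{eq:lin}
\p_tg=\cL g+F+F_1+\dv_pG+\cM a,
\end{equation}
and put $\cS=\|g(t_0)\|_{\cH^s}+\|F_1\|_{L^1\cH^s}+\nu^{-1/2}\|G\|_{L^2\cH^s}+\|a\|_{L^2H^s}$. The source $F$ is allowed to be one derivative rougher than the others.

\begin{lemma}[Velocity estimate]\label{lem:W}
For every $\sigma>0$, solutions of \eqref{eq:lin} satisfy
\[
\|w[g]\|_{L^2H^s}\les\cS+\sigma^{1/2}\|g_{\neq}\|_{L^2\cH^s}+\sigma^{-1/2}\|F\|_{L^2\cH^{s-1}}.
\]
\end{lemma}

\begin{proof}
Fix $k\neq0$ and $\varsigma>0$, and let $L_k=-ik\cdot p+\nu\Delta_p-\kappa|k|^2$. By symmetry,
\begin{equation}\label{eq:transfer}
\int b_k\otimes(z+\varsigma-L_k)^{-1}b_k\,dp=\frac1{|k|}\,\gamma_{\nu/|k|}\Big(\frac{z+\varsigma+\kappa|k|^2}{|k|}\Big)(I-\hat k\otimes\hat k).
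\end{equation}
Suppose that $\p_th=(L_k-\varsigma)h+b_k\cdot a(t)$ and $h(t_0)=0$. Plancherel's theorem and Lemma~\ref{lem:gamma} give $\|\int b_kh\,dp\|_{L^2_t}\les|k|^{-1}\|a\|_{L^2_t}$. The energy identity then gives
\begin{equation}\label{eq:kato}
\|h\|_{L^\infty L^2}^2+\varsigma\|h\|_{L^2L^2}^2+\nu\|\nabla_ph\|_{L^2L^2}^2\les|k|^{-1}\|a\|_{L^2_t}^2.
\end{equation}
The backward adjoint problem obeys the same bound, since $L_k^*=L_{-k}$. By duality, any solution of $\p_th=(L_k-\varsigma)h+F+F_1+\dv_pG$ satisfies
\begin{equation}\label{eq:dual}
|k|^{1/2}\Big\|\int b_kh\,dp\Big\|_{L^2_t}\les\|h(t_0)\|+\|F_1\|_{L^1L^2}+\varsigma^{-1/2}\|F\|_{L^2L^2}+\nu^{-1/2}\|G\|_{L^2L^2}.
\end{equation}

Take $\varsigma=\sigma|k|$. In mode $k$ of \eqref{eq:lin}, replace $L_k$ by $L_k-\varsigma$ and $F_k$ by $F_k+\varsigma g_k$. Duhamel's formula gives a Volterra equation
\[
w_k+\iota d\bp\,K*w_k=w_k^\flat,
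\]
where $K$ has Laplace transform \eqref{eq:transfer} and $w_k^\flat$ is generated by the data and the sources. Lemma~\ref{lem:gamma} and the Paley--Wiener theorem yield $\|w_k\|_{L^2_t}\les\|w_k^\flat\|_{L^2_t}$. By \eqref{eq:dual}, the source $F_k+\varsigma g_k$ contributes $O(\sigma^{-1/2}|k|^{-1}\|F_k\|_{L^2L^2}+\sigma^{1/2}\|g_k\|_{L^2L^2})$ to $w_k^\flat$. The other contributions sum over $k$ to $O(\cS)$, by Minkowski's inequality in the case of $F_1$.
\end{proof}

\begin{lemma}[Integrated enhancement]\label{lem:Z}
Solutions of \eqref{eq:lin} satisfy
\[
\nu^{1/4}\|g_{\neq}\|_{L^2\cH^s}\les\|g\|_{L^\infty\cH^s}+\nu^{1/2}\|\nabla_pg\|_{L^2\cH^s}+\|w[g]\|_{L^2H^s}+\cS+\nu^{-1/4}\|F\|_{L^2\cH^{s-1}}.
\]
\end{lemma}

\begin{proof}
\emph{Step 1. A resolvent bound.} Let $\tau\in\R$, $k\ne0$ and $(i\tau-L_k)h=R$. We claim that
\begin{equation}\label{eq:res}
\nu^{1/4}\|h\|\les\nu^{1/2}\|\nabla_ph\|+\nu^{-1/4}|k|^{-1}\|R\|.
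\end{equation}
Let $\theta\in[0,\pi]$ be the angle between $p$ and $k$, and let $\cos\theta_0$ be the point of $[-1,1]$ nearest to $-\tau/|k|$. Put $\ell=\nu^{1/4}/10$ and $U=\{|\theta-\theta_0|\ge\ell\}$. Let $\chi$ be the truncation of $(\theta_0-\theta)/\ell$ to $[-1,1]$. Then $\chi\,(\tau+k\cdot p)$ is nonnegative everywhere and $\gtrsim|k|\ell^2$ on $U$. Pairing the equation with $\chi h$ and taking imaginary parts gives
\[
|k|\ell^2\|h\|_{L^2(U)}^2\les\nu\ell^{-1}\|\nabla_ph\|\|h\|+\|R\|\|h\|.
\]
The set $U$ fills a fixed fraction of every geodesic ball of radius $5\ell$. Poincar\'e's inequality on a cover by such balls with bounded overlap gives $\|h\|^2\les\|h\|_{L^2(U)}^2+\ell^2\|\nabla_ph\|^2$. These two bounds imply \eqref{eq:res}.

\emph{Step 2. Reduction to Step 1.} Let $g^1$ solve
\[
\p_tg^1=(L-\nu^{1/2})g^1+F_1+\dv_pG+\cM(a+w[g]),\qquad g^1(t_0)=0.
\]
The energy estimate and \eqref{eq:kato} give
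\[
\|g^1\|_{L^\infty\cH^s}+\nu^{1/4}\|g^1\|_{L^2\cH^s}+\nu^{1/2}\|\nabla_pg^1\|_{L^2\cH^s}\les\cS+\|w[g]\|_{L^2H^s}.
\]
Set $g^2=g-g^1$ and $\vartheta(t)=\min\{1,\nu^{1/2}\operatorname{dist}(t,\R\setminus(t_0,t_1))\}$. On the whole line,
\[
(\p_t-L)(\vartheta g^2)=\vartheta(F+\nu^{1/2}g^1)+\vartheta'g^2.
\]
Take the Fourier transform in $t$, apply \eqref{eq:res}, and sum over $k\neq0$. Within $(t_0,t_1)$, $\vartheta$ differs from $1$ on a set of length at most $2\nu^{-1/2}$. Hence both $\nu^{-1/4}\|\vartheta'g^2\|_{L^2\cH^s}$ and $\nu^{1/4}\|(1-\vartheta)g^2\|_{L^2\cH^s}$ are $O(\|g^2\|_{L^\infty\cH^s})$, and the lemma follows.
\end{proof}

\subsection{Nonlinear estimates}
Define
\[
\|g\|_X=\|g\|_{L^\infty\cH^s}+\nu^{1/2}\|\nabla_pg\|_{L^2\cH^s}+\nu^{1/4}\|g_{\neq}\|_{L^2\cH^s}+\|w[g]\|_{L^2H^s}.
\]
For $s>d/2$ and a real, mean-free, divergence-free field $v(x)$, we have the standard bounds
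\begin{equation}\label{eq:prod}
\|v\cdot\nabla_xg\|_{\cH^{s-1}}+\|\nabla v\,g\|_{\cH^s}\les\|\nabla v\|_{H^s}\|g\|_{\cH^s},\qquad|\langle v\cdot\nabla_xg,g\rangle_{\cH^s}|\les\|\nabla v\|_{H^s}\|g_{\neq}\|_{\cH^s}^2.
\end{equation}
The first is the algebra property, since $v\cdot\nabla_xg=\dv_x(vg)$. The second is the usual commutator estimate; $g_0$ does not contribute to that pairing.

\begin{proposition}[Quasilinear estimate]\label{prop:Q}
Let $s>d/2$. There is $\delta_0>0$ with the following property. Suppose that $v(t)$ is as above, $\|\nabla v\|_{L^2H^s}\le\delta_0\nu^{1/2}$, $\|g\|_X<\infty$, and
\[
\p_tg=\cL g+B(v,g)+F_2+F_1+\dv_pG+\cM a,
\]
where $F_2$ has zero $x$-average. Then $\|g\|_X\les\mathcal D:=\cS+\nu^{-1/4}\|F_2\|_{L^2\cH^s}$.
\end{proposition}

\begin{proof}
Write $\|g\|_X=X=E+Z+W$, where $E$ is the sum of the first two terms. The energy identity and \eqref{eq:prod} give
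\[
E^2\les W^2+\mathcal DX+\delta_0X^2.
\]
Next regard the equation as \eqref{eq:lin}, with $F=F_2-v\cdot\nabla_xg$ and with the rest of $B(v,g)$ included in $G$. By \eqref{eq:prod}, the resulting quantity $\cS+\nu^{-1/4}\|F\|_{L^2\cH^{s-1}}$ is $O(\mathcal D+\delta_0X)$. Lemma~\ref{lem:Z}, and Lemma~\ref{lem:W} with $\sigma=\theta^2\nu^{1/2}$ and $0<\theta<1$, give
\[
Z\les E+W+\mathcal D+\delta_0X,\qquad W\les\theta Z+\theta^{-1}(\mathcal D+\delta_0X).
\]
Together these imply
\[
X\les(\theta+\theta^{-1}\delta_0+\delta_0^{1/2})X+\theta^{-1}\mathcal D+(\mathcal DX)^{1/2}.
\]
Choose $\theta$ small, and then $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
For later use, we assume only that
\begin{equation}\label{eq:weaker}
\fin=\varphi^{\rm in}(p)+g^{\rm in},\qquad\|\varphi^{\rm in}\|_{H^1_p}\le\delta\nu^{1/4},\qquad\|g^{\rm in}\|_{\cH^s}\le\delta\nu^{1/2}.
\end{equation}

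\emph{Step 1. Global existence.} Let $\varphi=e^{\nu t\Delta_p}\varphi^{\rm in}$ and $g=f-\varphi$. Then $w[g]=w[f]$ and $\p_tg=\cL g+B(u,g)+B(u,\varphi)$. The term $F_2=B(u,\varphi)$ has zero $x$-average, and $\nu^{-1/4}\|F_2\|_{L^2\cH^s}\les\delta\|w\|_{L^2H^s}$. As long as $\|w\|_{L^2H^s}\le\delta_0\nu^{1/2}$, Proposition~\ref{prop:Q} gives $\|g\|_X\les\|g^{\rm in}\|_{\cH^s}+\delta\|g\|_X$. For small $\delta$, a continuity argument yields a global solution with $\|g\|_{X(0,\infty)}\les\|g^{\rm in}\|_{\cH^s}$.

\emph{Step 2. Nonzero modes.} We have
\[
\p_tf_{\neq}=\cL f_{\neq}+B(u,f_{\neq})+B(u,\varphi)+\big[B(u,g_0)-B(u,f_{\neq})_0\big].
\]
By Step 1, the bracket equals $\dv_pG$ with $\nu^{-1/2}\|G\|_{L^2\cH^s}\les\delta\|w\|_{L^2H^s}$. Proposition~\ref{prop:Q} therefore gives $\|f_{\neq}\|_{X(t,\infty)}\les\|f_{\neq}(t)\|_{\cH^s}$ for every $t\ge0$. Using this twice,
\[
\nu^{1/2}\tau\|f_{\neq}(t+\tau)\|_{\cH^s}^2\les\nu^{1/2}\int_t^{t+\tau}\|f_{\neq}\|_{\cH^s}^2\les\|f_{\neq}(t)\|_{\cH^s}^2.
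\]
So the norm halves in a time $C\nu^{-1/2}$, and
\begin{equation}\label{eq:neq}
\|f_{\neq}\|_{X(t,\infty)}\les e^{-c\nu^{1/2}t}\|\fin_{\neq}\|_{\cH^s}.
\end{equation}

\emph{Step 3. Zero mode.} Since $\int f_0\,dp=0$, the energy and Poincar\'e inequalities give, for small $c$,
\[
\frac d{dt}\|f_0\|^2+2c\nu\|f_0\|^2\les\nu^{-1}\|w\|_{L^2}^2\|f_{\neq}\|_{L^2}^2.
\]
By \eqref{eq:neq}, the integral of the right side against $e^{2c\nu t}$ is $O(\nu^{-1}\|\fin_{\neq}\|_{\cH^s}^4)=O(\|\fin_{\neq}\|_{\cH^s}^2)$. This completes the proof of \eqref{eq:decay}.
\end{proof}

\section{Norm inflation}\label{sec:B}

A flow of size $\e$ turns the swimmers through an $x$-dependent angle of size $\e$. This converts the frequency $\nu^{-1/2}$ in $p$ into the frequency $M$ in $x$. We detect the conversion with an oscillating test function.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Suppose that $\|f(t)\|_{\cH^s}\le\min(cM^s\e,1)$ for all $t\le1$ in the interval of existence, where $c\le1$. Then the solution exists on $[0,1]$. The constants below do not depend on $c$. Since $\|\nabla u\|_{L^\infty}\les1$, the $L^2$ energy estimate gives $\|f\|_{L^2}+\|\nabla u\|_{L^2}\les\e$.

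\emph{Step 1. The velocity is almost linear.} Let $f^1$, with $u^1$ and $w^1$, solve the linearized equations with $\nu=\kappa=0$ and data $p_1p_2\cos x_1$. It is smooth and contains only the modes $\pm e_1$. Put $K=M^3$. For $0<|k|\le K$, write Duhamel's formula for free transport, integrate against $b_k$, and move all derivatives off $f$. This gives
\[
|w_k-\e w^1_k|(t)\les\int_0^t|w_k-\e w_k^1|\,d\tau+\nu K^2\e+K\e^2.
\]
The modes $|k|>K$ of $w$ have $L^2$ norm $O(K^{-s}M^s\e)$. By Gr\"onwall's inequality, $s>1$ and $M\le\nu^{-1/24}$,
\begin{equation}\label{eq:almost}
\|\nabla u-\e\nabla u^1\|_{L^2}\les K^{3/2}(\nu K^2+K\e)\e+M^{-2s}\e\les M^{-2}\e.
\end{equation}

\emph{Step 2. The test function.} Let $V=e_1\cdot(I-p\otimes p)\nabla u^1p$, and solve $(\p_t+p\cdot\nabla_x)\Theta=V$ with $\Theta(0)=0$. At $t=0$, $V$ is a nonzero multiple of $p_1^2p_2\cos x_1$. We can therefore fix a small $t_*\in(0,1]$ and a smooth $\chi(x,p)\ge0$, $\chi\not\equiv0$, such that $\p_{x_1}\Theta(t_*)\ne0$ and $p\neq\pm e_1$ on the support of $\chi$. Set
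\[
\zeta=h\,e^{iM\Theta-i\nu^{-1/2}p_1},\qquad h=\chi(x+(t_*-t)p,p)\,e^{-(1-p_1^2)(t_*-t)}.
\]
The equation for $f$ gives
\[
\frac d{dt}\iint f\zeta=\iint f\big[\p_t+(p+u)\cdot\nabla_x+(\nabla u\,p)\cdot\nabla_p+\nu\Delta_p+\kappa\Delta_x\big]\zeta+d\bp\iint(\nabla u:p\otimes p)\zeta.
\]
Here $(\p_t+p\cdot\nabla_x)\zeta=(iMV+1-p_1^2)\zeta$. These two terms cancel the leading parts of $(\e\nabla u^1p)\cdot\nabla_p\zeta$ and $\nu\Delta_p\zeta$. By \eqref{eq:almost}, the rest of the first integral is
\[
O\big(\e\,[\nu^{-1/2}M^{-2}\e+M\e+\nu^{1/2}M]\big)=O(\e/M).
\]
One integration by parts in $p$ bounds the second integral by $O(\e M\nu^{1/2})=O(\e/M)$.

\emph{Step 3. Conclusion.} Nonstationary phase in $p$ gives $\iint\fin\zeta(0)=\frac\e{2i}\iint h(0)+O(\e\nu^{1/2})$. Hence $|\iint f\zeta(t_*)|\gtrsim\e$ if $M_0$ is large. Repeated integration by parts in $x_1$, followed by interpolation, gives $\|\zeta(t_*)\|_{\cH^{-s}}\les M^{-s}$. Thus $\|f(t_*)\|_{\cH^s}\gtrsim M^s\e$, which is a contradiction if $c$ is small.
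\end{proof}

\section{Landau damping}\label{sec:C}

In this section the hypotheses of Theorem~\ref{thm:C} are in force. Put $T_0=\nu^{-1/6}$ and $T_1=\nu^{-1/2}$. We compare $f$ with $f^L$ until time $T_0$, and with an explicit approximate solution until time $T_1$. At that point \eqref{eq:weaker} will hold.

We write $A\lea B$ if $A\le C_\eta\nu^{-\eta}B$ for every $\eta>0$. The symbol $\e_m$ stands for $\e\jb m^{-(N-C)}$, where the absolute constant $C$ may grow from line to line. We take $N$ so large that $\sum_m\jb m^{s+2}\e_m\les\e$ throughout. The rotation fields $\Omega_{ij}=p_i\p_{p_j}-p_j\p_{p_i}$ are skew-adjoint and commute with $\Delta_p$. The components of $\nabla_p$ are combinations of them with polynomial coefficients. We write $\Omega^j$ for any product of $j$ of them.

Let $w^0$ be the value of $w[f^L]$ when $\kappa=0$. For general $\kappa$,
\[
f^L_m=e^{-\kappa|m|^2t-im\cdot pt}\phi_m(t),\qquad\phi_m(t)=\fin_m+\int_0^te^{im\cdot p\tau}(\cM w^0)_m(\tau)\,d\tau.
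\]
Applied to a single mode, \eqref{eq:AO} gives $\|\jb t^{3/2-\eta}w^0_m\|_{L^2_t}\les_\eta\e_m$. Consequently, for $t\le T_0$ and $1\le j\le3$,
\begin{equation}\label{eq:phi}
\begin{gathered}
\int_0^{T_0}\jb\tau|w^0_m|\,d\tau\lea\e_m,\qquad\|w_m^0\|_{L^2(T_0,\infty)}\lea\e_m\nu^{1/4},\\
\|\phi_m(t)\|_{C^0}\les\e_m,\qquad\|\phi_m(t)\|_{C^j}\lea\e_mT_0^{j-1}.
\end{gathered}
\end{equation}

\subsection{Short times}

\begin{lemma}\label{lem:short}
The solution exists on $[0,T_0]$, and $\|f-f^L\|_{X(0,T_0)}\les\e\nu^{1/4}$.
\end{lemma}

\begin{proof}
Let $n=s+1\ge3$ and $1\le T\le T_0$. On $[0,T]$, consider
\[
\cE=\sum_{i+j\le n}T^{-2j}\|\nabla_x^i\Omega^jf\|_{L^2}^2,\qquad W_n=\|w\|_{L^2H^n}.
\]
We claim that
\[
\cE'\les(T^{-1}+T\|w\|_{H^n})\cE+\|w\|_{H^n}^2.
\]
Commuting with $p\cdot\nabla_x$ trades an $\Omega$ for a $\nabla_x$ and contributes $T^{-1}\cE$. The term $\cM w$ contributes $\|w\|_{H^n}^2$ when $j=0$, and $T^{-1}\cE$ otherwise. The top-order part of $B(u,f)$ is skew up to $O(\|\nabla u\|_{L^\infty})$. In its commutators, $i'\ge1$ derivatives may fall on $\nabla u$, at the cost of at most one additional $\Omega$ on $f$. These terms are $O(T\|w\|_{H^n}\cE)$, because $H^{n-i'}\cdot H^{i'-1}\subset L^2(\T^3)$. The remaining commutators satisfy the same bound without the factor $T$. This proves the claim.

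Hence $\cE\les\e^2+W_n^2$ as long as $T^{3/2}W_n\le1$. Now apply Lemma~\ref{lem:W} at regularity $n$, with $F=B(u,f)$ and $\sigma=\theta^2/T$:
\[
W_n\les\e+(\theta+\theta^{-1}T^{3/2}W_n)\sup\cE^{1/2}.
\]
Fix $\theta$ small. Since $T^{3/2}\e\le\nu^{1/12}$, a continuity argument gives existence and $\cE\les\e^2$ on $[0,T]$. Choosing $T=\max(1,t)$, we find $\|B(u,f)(t)\|_{\cH^s}\les\e\jb t\|w(t)\|_{H^s}$.

The difference $g=f-f^L$ solves $\p_tg=\cL g+B(u,f)+\nu\Delta_pf^L$ with zero data. Apply Proposition~\ref{prop:Q} with $v=0$, placing both sources in $F_1$ and writing $w=w[f^L]+w[g]$. By \eqref{eq:phi},
\[
\|g\|_X\lea\e^2+\e T_0^{3/2}\|g\|_X+\e\nu T_0^3,
\]
and the lemma follows.
\end{proof}

\subsection{An approximate solution}
For $\Psi\in C^1(S^2)$, let $|\Psi|_*$ be $\sup|\Psi|$ plus the supremum of the total variation of $\Psi$ along great circles. This is an algebra norm, and $|\Psi|_*\les\|\Psi\|_{C^1}$. One integration by parts in the polar angle about $\xi$ gives
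\begin{equation}\label{eq:osc}
\Big|\int_{S^2}e^{-i\xi\cdot p}\Psi\,dp\Big|\les\jb\xi^{-1}|\Psi|_*.
\end{equation}
Freeze $\phi_m=\phi_m(T_0)$. For $T_0\le t\le T_1$, define $f^a_0=0$ and
\[
f^a_m=e^{-\kappa|m|^2t-im\cdot pt}D_m\phi_m,\qquad D_m=\exp\big(-\tfrac13\nu t^3(|m|^2-(m\cdot p)^2)\big),\qquad m\ne0.
\]
Put $\omega(t)=\min(\nu^{-1/3},(\nu t)^{-1/2})$. On this interval $\omega\ge\nu^{-1/4}$.

\begin{lemma}\label{lem:app}
On $[T_0,T_1]$ we have $|e^{im\cdot pt}\nabla_p^jf^a_m|_*\lea\e_m\omega^j$ for $j=0,1,2$, and
\[
\|(\p_t-L)f^a\|_{L^1\cH^s}+\|f^a(T_1)\|_{\cH^s}+\|(f^a-f^L_{\neq})(T_0)\|_{\cH^s}+\|w[f^a]\|_{L^2H^s}\lea\e\nu^{1/4}.
\]
\end{lemma}

\begin{proof}
The factor $e^{-\kappa|m|^2t}$ only helps, so we omit it. Let $y=m\cdot p$, $q=|\nabla_py|$ and $E=e^{-ity}D_m$, so that $D_m=e^{-\nu t^3q^2/3}$. With $\varsigma=-i+\frac23\nu t^2y$, we compute
\[
\nabla_pE=t\varsigma(\nabla_py)E,\qquad(\p_t+iy-\nu\Delta_p)E=-\nu\big[t^2(1+\varsigma^2)q^2+t\dv_p(\varsigma\nabla_py)\big]E.
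\]
We have $\nu t^2\le1$, $t\le\omega^2$ and $tqD_m^{1/2}\les|m|\omega$. Hence $|\nabla_p^jE|\les|m|^C\omega^j$ for $j\le2$.

The components of $e^{ity}\nabla_p^jE$ have the form $PD_m$, with $P$ a polynomial of bounded degree. Along a great circle, the real and imaginary parts of such a function have boundedly many intervals of monotonicity. So $|PD_m|_*\les\sup|PD_m|$. The first assertion now follows from \eqref{eq:phi} and $T_0\le\omega$.

Next, $|1+\varsigma^2|\les\nu t^2|m|^2$. The formulas above and \eqref{eq:phi} give $|(\p_t-L_m)f_m^a|\lea\e_m\nu tD_m^{1/2}$. Since $\|D_m^{1/2}\|\les(\nu t^3)^{-1/2}$, this bounds the first two terms. The third is bounded because $\nu T_0^3=\nu^{1/2}$.

For the fourth, write $D_m=1+(D_m-1)$. By the definition of $\phi_m$,
\[
\int b_me^{-im\cdot pt}\phi_m\,dp=w_m^0(t)-\int_{T_0}^t\!\int b_me^{-im\cdot p(t-\tau)}(\cM w^0)_m(\tau)\,dp\,d\tau.
\]
As $\gamma_0$ is bounded, the $L^2_t$ norm of this is $\les\|w_m^0\|_{L^2(T_0,\infty)}\lea\e_m\nu^{1/4}$. For the other part, rotate so that $m=|m|e_1$. The nonzero components of $b_m$ are then $p_1p_j$, $j=2,3$, and $p_je^{-ity}=(i|m|t)^{-1}\Omega_{1j}e^{-ity}$. Integrate by parts, and use \eqref{eq:osc} together with
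\[
|D_m-1|_*+|\Omega D_m|_*\les|m|(\nu t^3)^{1/2}.
\]
The resulting bound is $\lea\e_mT_0\nu^{1/2}t^{-1/2}$, whose $L^2(T_0,T_1)$ norm is $\lea\e_m\nu^{1/3}$.
\end{proof}

\subsection{The echo term}
The term $B(u,f^a)$ is too large to be treated as a source in Proposition~\ref{prop:Q}. We remove it by solving a damped transport equation.

\begin{lemma}[Normal form]\label{lem:r}
Let $T\le T_1$, $W=\|w\|_{L^2(T_0,T;H^s)}$ and $\lambda_k=\nu^{1/3}\jb k$. Define $r$ by
\[
(\p_t+ik\cdot p+\kappa|k|^2+\lambda_k)r_k=B(u,f^a)_k,\qquad r(T_0)=0.
\]
Then, on $(T_0,T)$,
\[
\|r\|_{L^\infty\cH^s}+\nu^{1/6}\|r\|_{L^2\cH^{s+1}}+\nu^{1/3}\|r\|_{L^1\cH^{s+1}}+\nu^{1/2}\|\nabla_pr\|_{L^2\cH^s}+\|w[r]\|_{L^2H^s}\lea\e\nu^{-1/3}W.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:app}, both $r_k$ and $\nu^{1/3}\nabla_pr_k$ are sums, over $l+m=k$ with $l,m\ne0$, of terms
\[
h(t)=\int_{T_0}^te^{-\lambda_k(t-\tau)/2}e^{-i(kt-l\tau)\cdot p}\,\Psi(t,\tau,p)\,w_l(\tau)\,d\tau,\qquad|\Psi|_*\lea\e_m\omega(\tau).
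\]
For the gradient we have used $\nu^{1/3}(|k|(t-\tau)+\omega)e^{-\lambda_k(t-\tau)/2}\les1$. For nonzero $j\in\{k,l\}$ and any $t_*\in\R$,
\begin{equation}\label{eq:schur}
\int_\R e^{-\lambda_k|t|/4}\jb{j(t-t_*)}^{-1}dt\les|j|^{-1}\log(2+|j|/\lambda_k)\lea\jb m|j|^{-1}.
\end{equation}
Expand $\|h(t)\|^2$ as a double integral in $\tau,\tau'$. By \eqref{eq:osc}, the $p$-integral produces the factor $\jb{l(\tau-\tau')}^{-1}$. Since $2t-\tau-\tau'\ge|\tau-\tau'|$, Schur's test and \eqref{eq:schur} yield
\[
\|h(t)\|^2\lea\frac{\e_m^2}{|l|}\int_{T_0}^te^{-\lambda_k(t-\tau)/2}\omega(\tau)^2|w_l(\tau)|^2\,d\tau.
\]
As $\omega\le\nu^{-1/3}$, summing over $l$ and $m$ gives the $L^\infty\cH^s$ bound.

Moreover, $\omega(\tau)^2/\omega(t)^2\le1+\lambda_k(t-\tau)$ and $|l|\lambda_k\gtrsim\nu^{1/3}\jb k^2/\jb m$. Integrating in $t$ and summing, we obtain
\[
\|r/\omega\|_{L^2\cH^{s+1}}+\nu^{1/3}\|\nabla_pr/\omega\|_{L^2\cH^{s+1}}\lea\e\nu^{-1/6}W.
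\]
The next three bounds follow, since $\|\omega\|_{L^\infty}\le\nu^{-1/3}$ and $\|\omega\|_{L^2(T_0,T_1)}\lea\nu^{-1/2}$.

Finally, for $k\neq0$, \eqref{eq:osc} gives
\[
\Big|\int b_kh(t)\,dp\Big|\lea\e_m\nu^{-1/3}\int_{T_0}^te^{-\lambda_k(t-\tau)/2}\jb{kt-l\tau}^{-1}|w_l(\tau)|\,d\tau.
\]
Schur's test, with \eqref{eq:schur} for $j=k$ and for $j=l$, bounds $w[r]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Let $\varphi=e^{\nu t\Delta_p}\fin_0$, and write $f=f^a+\varphi+r+g$ on $[T_0,T]$, where $T\le T_1$. Lemmas~\ref{lem:short} and~\ref{lem:app}, with $\|\varphi(T_0)-\fin_0\|\les\e\nu T_0$, give $\|g(T_0)\|_{\cH^s}\lea\e\nu^{1/4}$. The remainder $g$ solves the equation of Proposition~\ref{prop:Q} with $v=u$ and
\begin{gather*}
F_1=\nu^{1/3}\jb{\nabla_x}r-u\cdot\nabla_xr-(\p_t-L)f^a,\qquad F_2=B(u,\varphi),\\
G=\nu\nabla_pr-(I-p\otimes p)(\nabla u\,p)r,\qquad a=w[f^a]+w[r].
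\end{gather*}
Make the bootstrap assumption $W\le\delta_0\nu^{1/2}$. Then
\[
\|u\cdot\nabla_xr\|_{L^1\cH^s}\les\nu^{1/2}\|r\|_{L^2\cH^{s+1}},\qquad\nu^{-1/2}\|\nabla u\,r\|_{L^2\cH^s}\les\|r\|_{L^\infty\cH^s},
\]
and $\nu^{-1/4}\|F_2\|_{L^2\cH^s}\les\e\nu^{-1/4}W$. Since $w=w[g]+a$, Proposition~\ref{prop:Q} and Lemmas~\ref{lem:app} and~\ref{lem:r} give
\[
W+\|g\|_X\lea\e\nu^{1/4}+\e\nu^{-1/3}W.
\]
The last term is absorbed because $\beta>1/3$. Thus $W+\|g\|_X\lea\e\nu^{1/4}\le\nu^{7/12}$, and the bootstrap closes up to $T_1$.

In particular, $\|f\|_{\cH^s}\les\e$ on $[0,T_1]$, and $\|(f-\varphi)(T_1)\|_{\cH^s}\lea\e\nu^{1/4}$. So \eqref{eq:weaker} holds at time $T_1$, and the proof of Theorem~\ref{thm:A} applies from there. Combining \eqref{eq:neq}, the bound on $W$, \eqref{eq:phi} and Lemma~\ref{lem:short}, we get
\[
\|\nabla u-\nabla u^L\|_{L^2(\R_+;H^s)}\lea\e\nu^{1/4}.
\]
Since $\alpha/6<1/4$, this and \eqref{eq:AO} imply \eqref{eq:LD}. These bounds give \eqref{eq:decay} for $t\le T_1$, and the proof of Theorem~\ref{thm:A} gives it afterwards.
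\end{proof}

\section{Echoes}\label{sec:D}

We work with functions of $(x_1,p)$ that are even in $p_3$ if $d=3$. In this section $k\in\mathbb Z$, $w_k=\int p_1p_2f_k\,dp$ for $k\ne0$, and $w_0=0$. Then $\nabla u=-\iota w\,e_2\otimes e_1$ and $u\cdot\nabla_xf=0$. With $\kappa=0$, the system reduces to
\[
\p_tf+p_1\p_{x_1}f-\nu\Delta_pf=-\iota d\bp\,p_1p_2w+\iota wQf,\qquad Qh=\dv_p[p_1(e_2-p_2p)h].
\]
If $h=h(p_1)$, then $Qh=-p_2(p_1^2h'+dp_1h)$. Fix an integer $n\ge\max(2,N/\delta)$, and set
\[
\e=T^{-1+\delta},\qquad\Lambda=\e T=T^\delta,\qquad\rho=C_*\Lambda,\qquad A=T^{-3/2-4\delta},
\]
where $C_*\ge1$ is chosen below. We take
\[
\fin=\e\cos x_1+A\rho^{-n}p_2\cos(nx_1+Tp_1/2),
\]
so that $\|\fin\|_{H^N}\les\e$. The second term unmixes at time $T/(2n)$. It then excites the modes $n-1,\dots,1$ in turn, gaining a factor of order $\Lambda$ each time. The rest of the section makes this precise.

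\subsection{The background wave}
The function $f^b=\e e^{tL}\cos x_1$ depends on $p$ only through $p_1$. It generates no flow and is therefore an exact solution. Write $f^b_{\pm1}=\frac\e2e^{\mp ip_1t}\phi_\pm$. Then
\[
\p_t\phi_\pm=\nu\big(\Delta_p\mp2it\nabla_pp_1\cdot\nabla_p\mp it\Delta_pp_1-t^2|\nabla_pp_1|^2\big)\phi_\pm,\qquad\phi_\pm(0)=1.
\]
Energy estimates give $\frac d{dt}\|\phi_\pm\|_{H^j}^2\les_j\nu\jb t^2\|\phi_\pm\|_{H^j}^2$. On $[0,T]$ we thus have $\phi_\pm=1+O(\nu T^3)$ in every $H^j$, and hence in every $C^j([-1,1])$ as a function of $p_1$.

The perturbation $g=f-f^b$ satisfies
\begin{equation}\label{eq:g}
(\p_t+ikp_1)g_k=p_2\sum_{|m|\le1}e^{-imp_1t}\Phi_m(t,p_1)\,w_{k-m}+S_k,\qquad S=\nu\Delta_pg+\iota wQg,
\end{equation}
where
\[
\Phi_0=-\iota d\bp\,p_1,\qquad\Phi_{\pm1}=-\tfrac12\iota\e\,(\mp itp_1^2+p_1^2\p_{p_1}+dp_1)\phi_\pm.
\]
In particular, $\|\Phi_{\pm1}(t)\|_{C^2}\les\e\jb t$. We will use
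\begin{equation}\label{eq:osc2}
\Big|\int p_2^2\,\Phi(p_1)e^{-i\xi p_1}dp\Big|\les\jb\xi^{-3/2}\|\Phi\|_{C^2}.
\end{equation}
To prove it, write the integral over $[-1,1]$ with the weight $\varrho$ of Lemma~\ref{lem:gamma}. Cut off a $|\xi|^{-1}$-neighborhood of the endpoints, and integrate by parts twice in the rest.

\subsection{Upper bounds}
We use analytic norms in $p$, in the spirit of \cite{MV}:
\[
\|h\|_a=\sum_{j\ge0}\frac{a^j}{j!}\sum_{\Omega^j}\|\Omega^jh\|,\qquad0<a\le1.
\]
The inner sum runs over all products of $j$ rotation fields. Note that $\sum_\Omega\|\Omega h\|_a=\p_a\|h\|_a$. Leibniz's rule gives $\|Qh\|_a\le C_2(\|h\|_a+\p_a\|h\|_a)$. It also shows that, if $(\p_t+ikp_1-\nu\Delta_p)h=F$ and $a=a(t)$, then
\begin{equation}\label{eq:CK}
\frac d{dt}\|h\|_a\le C_1a|k|\|h\|_a+a'\,\p_a\|h\|_a+\|F\|_a.
\end{equation}
Let $a_0=1/(C_1T)$. Applying \eqref{eq:CK} with $a\equiv2a_0$ gives $\|p_2e^{iTp_1/2}\|_{2a_0}\les1$ and $\|f^b_{\pm1}\|_{2a_0}\les\e$ on $[0,T]$. By convexity in $a$, $\|Qf^b_{\pm1}\|_{a_0}\les\Lambda$. Define
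\[
\varpi_k(t)=(\rho e^{1-t/T})^{|k|},\qquad a(t)=a_0-4C_2\int_0^t\sum_k\varpi_k|w_k|\,d\tau.
\]
On an interval $[0,T']\subset[0,T]$, put $W_k=\|\varpi_kw_k\|_{L^2_t}$ and $\Sigma_k=\|\varpi_kS_k\|_{L^1L^2}$. Let $W$ and $\Sigma$ be their sums over $k$.

\begin{lemma}\label{lem:echo}
For a suitable $C_*$ and all large $T$, the solution exists on $[0,T]$ and $W\les A$. Moreover, $\Sigma+W_{n+1}=o(A)$ as $T\to\infty$, uniformly in $0\le\nu\le T^{-3-4\delta}$.
\end{lemma}

\begin{proof}
Let $Y=\sum_k\sup_t\varpi_k\|g_k\|$ and $H=\sum_k\sup_t\varpi_k\|g_k\|_{a(t)}$. Make the bootstrap assumption $W\le T^{\delta/2}A$. Then $\int\sum_k\varpi_k|w_k|\le T^{1/2}W=o(1/T)$, so $a\ge a_0/2$.

\emph{Step 1. The analytic norm.} Apply \eqref{eq:CK} to $g_k$, multiply by $\varpi_k$, integrate in time, and sum using $\varpi_{k+l}\le\varpi_k\varpi_l$. The decrease of $\varpi_k$ absorbs the term $C_1a|k|$. The decrease of $a$ absorbs the derivative in $wQg$. We obtain $H\les A+T^{1/2}W(H+\rho\Lambda)$, and hence
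\[
H\les A+TW.
\]
The same computation applies to Galerkin truncations in $k$ and in spherical harmonics. As usual in Cauchy--Kovalevskaya arguments, it gives a local solution that continues as long as $H$ stays bounded and $a$ stays away from zero.

\emph{Step 2. The remainder.} For every $J$ we have $\|h\|_{H^J}\les_JT^J\|h\|_{a_0/2}$. Splitting $h$ at spherical degree $T^{1+\delta/2}$ gives
\[
\|h\|_{H^j}\les T^j(T^\delta\|h\|+T^{-1}\|h\|_{a_0/2}),\qquad j\le2.
\]
Therefore
\[
\Sigma\les(\nu T^3+T^{3/2}W)(T^\delta Y+T^{-1}H)\les T^{-7\delta/2}(T^\delta Y+A+W).
\]

\emph{Step 3. The $L^2$ norm.} Expanding the square and using \eqref{eq:osc2}, we find, for $l\ne0$,
\[
\Big\|\int_0^tp_2e^{ilp_1\tau}\Phi_m(\tau)w_l(\tau)\,d\tau\Big\|\les\Lambda\|w_l\|_{L^2(0,t)}.
\]
Duhamel's formula for \eqref{eq:g} then gives $Y\les A+\rho\Lambda W+\Sigma$.

\emph{Step 4. The velocity.} Since $w_{-k}=\overline{w_k}$, it suffices to take $k\ge1$. Let $J_j(\xi)=\int p_1^jp_2^2e^{-i\xi p_1}dp$. From \eqref{eq:g},
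\begin{equation}\label{eq:volt}
w_k+\iota d\bp\int_0^tJ_2(k(t-\tau))w_k(\tau)\,d\tau=\frac{A}{2\rho^n}\mathbf 1_{k=n}J_1\Big(nt-\frac T2\Big)+R_k^+w_{k+1}+R_k^-w_{k-1}+e_k.
\end{equation}
Here $e_k$ is the contribution of $S_k$. By Plancherel's theorem in $p_1$, $\|\varpi_ke_k\|_{L^2_t}\les\Sigma_k$. With $l=k\pm1$, the operator $R_k^\pm$ has kernel
\[
\mathbf 1_{\tau<t}\int p_1p_2^2\,\Phi_{\mp1}(\tau,p_1)e^{-i(kt-l\tau)p_1}dp=O\big(\e\jb\tau\jb{kt-l\tau}^{-3/2}\big).
\]
Schur's test gives $\|R_k^+\|_{L^2\to L^2}\les\Lambda$. For $l=k-1$ we have $kt-l\tau\ge t$, so the Hilbert--Schmidt norm of $R_k^-$ is $O(\e T^{1/2})$.

By \eqref{eq:P}, the operator on the left of \eqref{eq:volt} has an inverse that is bounded on $L^2_t$, uniformly in $k$. This remains true with the weight $\varpi_k$, which shifts the Laplace variable to the right. Hence
\begin{equation}\label{eq:Wk}
W_k\le C_3\frac\Lambda\rho W_{k+1}+C\big(A\mathbf 1_{k=n}+\rho\e T^{1/2}W_{k-1}+\Sigma_k\big),
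\end{equation}
with $C_3$ independent of $C_*$. Choose $C_*\ge2C_3$. Since $\rho\e T^{1/2}\to0$, summing \eqref{eq:Wk} gives $W\les A+\Sigma$.

Steps 2 and 3 now give $\Sigma\les T^{-\delta/2}(A+\Sigma)$. Thus $\Sigma=o(A)$ and $W\les A$, which closes the bootstrap. Summing \eqref{eq:Wk} over $k>n$ only, we get $W_{n+1}=o(A)$.
\end{proof}

\subsection{The lower bound}

\begin{proof}[Proof of Theorem~\ref{thm:D}]
For $1\le k\le n$, define
\[
U_k(\xi)=A^{-1}\rho^k\,w_k\Big(\frac{T/2+\xi}k\Big),
\]
extended by zero where the time lies outside $[0,T]$. By Lemma~\ref{lem:echo}, these functions are bounded in $L^2(\R)$. Take any sequence of admissible pairs $(T,\nu)$ with $T\to\infty$, and pass to a subsequence along which $U_k\rightharpoonup U_k^\infty$ for each $k$.

Multiply \eqref{eq:volt} by $A^{-1}\rho^k$. The terms $e_k$, $R_k^-w_{k-1}$ and $R_n^+w_{n+1}$ then tend to zero in $L^2$. In the variables $\xi=kt-T/2$ and $\xi'=(k+1)\tau-T/2$, the kernel of $\rho^{-1}R_k^+$ is $O(\jb{\xi-\xi'}^{-3/2})$. For fixed $\xi,\xi'$, the condition $\tau<t$ holds when $T$ is large, and $\e\tau/\Lambda\to1/(2k+2)$. So this kernel converges pointwise to $c_kJ_3(\xi-\xi')$, where
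\[
c_k=-\frac{i\iota}{4C_*(k+1)^2}\neq0.
\]
Testing against compactly supported functions and using dominated convergence, we obtain
\[
U_k^\infty+\frac{\iota d\bp}k(\mathbf 1_{\xi>0}J_2)*U_k^\infty=\begin{cases}\frac12J_1,&k=n,\\ c_kJ_3*U_{k+1}^\infty,&1\le k<n.\end{cases}
\]
Each $J_j$ is integrable, and the Fourier transforms of $J_1$ and $J_3$ are nonzero almost everywhere on $(-1,1)$. By downward induction on $k$, the same is true of the Fourier transform of $U_k^\infty$. In particular, $U_1^\infty\ne0$.

Since the sequence was arbitrary, $\|U_1\|_{L^2(-T/4,T/4)}\gtrsim1$ for all large $T$, uniformly in $\nu$. Therefore
\[
\|\nabla u\|_{L^2(T/4,T;L^2)}\gtrsim A/\rho\gtrsim T^{-3/2-5\delta}.\qedhere
\]
\end{proof}

\appendix
\section{Strong solutions}\label{app}

Let $\nu>0$, $\kappa\ge0$ and $s>d/2$. A strong solution is a distributional solution with $f\in C_t\cH^s$ and $\nabla_pf\in L^2_t\cH^s$. The local theory is standard; the case $s=2$ is in \cite[Appendix B]{AO}. We record the estimates needed for general $s$.

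By \eqref{eq:prod}, the Fourier truncations of the system satisfy
\[
\frac d{dt}\|f\|_{\cH^s}^2+\nu\|\nabla_pf\|_{\cH^s}^2\les_\nu\|f\|_{\cH^s}^2+\|f\|_{\cH^s}^4.
\]
Since $H^1\cdot H^{s-1}\subset L^2$ and $H^s\subset L^\infty$, two solutions satisfy
\[
\frac d{dt}\|f-\tilde f\|_{L^2}^2\les_\nu\big(1+\|f\|_{\cH^s}^2+\|\tilde f\|_{\cH^s}^2\big)\|f-\tilde f\|_{L^2}^2.
\]
These bounds give existence, uniqueness, and continuation as long as $\|f\|_{\cH^s}$ stays bounded. Mollification in $x$ and the commutator bound in \eqref{eq:prod} justify continuity in time and the energy inequalities used above. Higher regularity of the data persists by the usual tame estimates. No sign condition on $\psi$ is used.

\end{document}
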